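\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\bdeg}{bdeg}
\DeclareMathOperator{\Exc}{Exc}

\begin{document}

\title[Optimal birational bounds]{Optimal birational bounds for rationally connected varieties of Calabi--Yau type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a rationally connected $3$-fold of $\epsilon$-CY type is birational to a hypersurface of degree $O(\epsilon^{-2})$, and that this order is optimal, even for Fano $3$-folds. For pairs we find the optimal order in every dimension $d$. Namely, a rationally connected $\epsilon$-lc pair with nef anti-log canonical divisor is crepant to a cover of $\bP^d$ whose degree is bounded independently of $\epsilon$, with ramification and boundary of degree $O(\epsilon^{-(2^{d-1}-1)})$.
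\end{abstract}

\keywords{Calabi--Yau pairs, birational boundedness, rationally connected}
\maketitle

\section{Introduction}
The ground field is $\bC$.

A normal projective variety $X$ is \emph{of $\epsilon$-CY type} if it carries an effective $\bR$-divisor $B$ with $(X,B)$ $\epsilon$-klt and $K_X+B\equiv0$. Following Alexeev \cite{Ale94} and M\textsuperscript{c}Kernan--Prokhorov \cite{MP04}, one expects the rationally connected varieties of this kind to share the boundedness properties of Fano varieties.

Chen, Di Cerbo, Han, Jiang, and Svaldi \cite{CDHJS} proved that rationally connected $3$-folds of $\epsilon$-CY type are birationally bounded. Birkar, Di Cerbo, and Svaldi \cite{BDCS} improved this to boundedness in codimension one, assuming only that $-(K_X+B)$ is nef. Birkar \cite[Theorem 1.6]{Bir23} extended their result to all dimensions. Recently Xu \cite{Xu26} proved that rationally connected klt log Calabi--Yau pairs of fixed dimension and index are log bounded, assuming the existence of good minimal models.

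These theorems give no estimate for how the bounded family grows as $\epsilon\to0$. It must grow, because klt Fano $3$-folds are birationally unbounded \cite{Lin03}. Write $\bdeg(X)$ for the least degree of a hypersurface in $\bP^{\dim X+1}$ birational to $X$. A set of varieties of fixed dimension is birationally bounded exactly when $\bdeg$ is bounded on it. So the quantitative form of the problem is the following.

\begin{question}\label{q}
What is the order of growth, as $\epsilon\to0$, of the largest value of $\bdeg(X)$ on rationally connected $d$-folds of $\epsilon$-CY type?
\end{question}

For Fano varieties one can use the anti-pluricanonical systems. A polynomial bound for the anticanonical volume in dimension three is due to Jiang and Zou \cite{JZ23}. Bie, Du, and Yu \cite{BDY26} have obtained sharp polynomial bounds for anticanonical volumes, together with polynomial effective birationality. Bounds of this kind give birational models of polynomial degree in the Fano case. In Question~\ref{q}, however, $-K_X$ need not be big and no polarization is given. To our knowledge, no polynomial bound was known in this generality, and the optimal order was not known even for Fano $3$-folds.

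Our first result answers the question in the setting of \cite{CDHJS}.

\begin{thm}\label{main3}
There are constants $c,C>0$ with the following properties. Every rationally connected $3$-fold $X$ of $\epsilon$-CY type satisfies
\[
\bdeg(X)\le C\epsilon^{-2}.
\]
For every sufficiently small $\epsilon>0$ there is a Fano $3$-fold $X$ of $\epsilon$-CY type with $\bdeg(X)\ge c\epsilon^{-2}$.
\end{thm}

For pairs we obtain the optimal order in all dimensions. Let $(X,B)$ be a pair of dimension $d$, and let $\pi\colon Y\to\bP^d$ be a finite morphism from a normal variety birational to $X$. Put $\deg P=P\cdot\pi^*\OO(1)^{d-1}$ for a divisor $P$ on $Y$. The crepant transform $B_Y$ of $B$ may have negative coefficients, and we measure it by
\[
\|B_Y\|=\sum_{P\subset Y}|1-a(P,X,B)|\deg P,
\]
where $P$ runs over the prime divisors and $a$ denotes the log discrepancy.

\begin{thm}\label{mainlog}
For each positive integer $d$ there are $c,C>0$, depending only on $d$, with the following properties.
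\begin{enumerate}
\item Let $0<\epsilon\le1$. Let $(X,B)$ be a projective $\epsilon$-lc pair of dimension $d$ with $X$ rationally connected and $-(K_X+B)$ nef. Then there is $\pi\colon Y\to\bP^d$ as above with
\[
\deg\pi\le C\qquad\text{and}\qquad \|B_Y\|\le C\epsilon^{-(2^{d-1}-1)}.
\]
The second bound also holds for the degree of the ramification divisor of $\pi$, and for the total degree of the prime divisors contracted by $Y\dashrightarrow X$.
\item For every sufficiently small $\epsilon>0$ there is such a pair, with $K_X+B\sim_\bQ0$, for which $\|B_Y\|\ge c\epsilon^{-(2^{d-1}-1)}$ for every $\pi\colon Y\to\bP^d$, of any degree.
\end{enumerate}
\end{thm}

Theorem~\ref{main3} is the case $d=3$ of the next result.

\begin{thm}\label{mainhyp}
For each $d\ge2$ there are $c,C>0$, depending only on $d$, with the following properties.
\begin{enumerate}
\item Every $X$ as in Theorem~\ref{mainlog}(1) satisfies $\bdeg(X)\le C\epsilon^{-(2^{d-1}-2)}$.
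\item If $d\ge3$, then for every sufficiently small $\epsilon>0$ there is a Fano $d$-fold $X$ of $\epsilon$-CY type with $\bdeg(X)\ge c\epsilon^{-2^{d-2}}$.
\end{enumerate}
\end{thm}

For $d\ge4$ this determines the exponent in Question~\ref{q} up to a factor less than two; its exact value remains open. The constants $C$ are not explicit. They come from the boundedness theorems of \cite{Bir21,Bir23}, which we apply only to $\frac12$-lc varieties.

The upper bounds are proved in Section~\ref{sec3} and the lower bounds in Section~\ref{sec4}.

\section{Preliminaries}
Our terminology is that of \cite{KM}. Unless stated otherwise, $c$ and $C$ are positive constants which depend only on the dimension and may change from line to line. Without loss of generality $0<\epsilon\le\frac12$.

\subsection{Pairs and Mori fibrations}
We write $A_X(Q)=a(Q,X,0)$. For a $\bQ$-Cartier divisor $D$, the coefficient of $Q$ in its pull-back is $\ord_QD$. A log smooth sub-pair with coefficients at most $1-\epsilon$ has all log discrepancies at least $\epsilon$. Hence an $\epsilon$-lc pair stays $\epsilon$-lc when we add a general member, with small coefficients, of a semiample $\bQ$-linear system.

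A \emph{Mori fibration} $f\colon X\to Z$ is a $K_X$-negative extremal contraction of fiber type, with $X$ projective, $\bQ$-factorial, and klt. Then $Z$ is $\bQ$-factorial, and a $\bQ$-divisor which is numerically trivial over $Z$ is $\bQ$-linearly equivalent to a pull-back. In particular every vertical prime divisor on $X$ maps onto a divisor of $Z$.

\subsection{Pluricanonical forms}
A \emph{divisor} of a function field $L$ is a prime divisor on a normal model of $L$, identified with its valuation. If $K\subset L$ is a subfield and $\ord_Q|_K=m_Q\ord_P$ with $m_Q\ge1$, we say that $Q$ \emph{lies over} $P$.

For a nonzero rational $q$-canonical form $\omega$ of $L$, put
\[
a_\omega(Q)=1+\tfrac1q\ord_Q\omega,\qquad a_\omega(b\ord_Q)=b\,a_\omega(Q)\quad(b\in\bQ_{>0}).
\]
By the Hurwitz formula, $a_\omega(v)$ does not change when $v$ is extended to a finite extension of $L$. On a $\bQ$-Gorenstein projective model $X$ we have $a_\omega(Q)=A_X(Q)+\frac1q\ord_Q(\dv_X\omega)$. For $x=(x_1,\dots,x_r)$, we abbreviate $dx_1\wedge\dots\wedge dx_r$ to $dx$, and define $\dlog x$ similarly.

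\begin{lem}\label{dlog}
Let $Q$ be a divisor of $L$.
\begin{enumerate}
\item If $u=(u_1,\dots,u_d)$ is a transcendence basis of $L/\bC$, then $a_{\dlog u}(Q)\ge0$. Equality holds if $\ord_Qu_1\ne0$ and $u_2,\dots,u_d$ are units at $Q$ with algebraically independent residues.
\item Suppose that $Q$ lies over a divisor $P$ of $K$. Let $\theta$ be a nonzero top form of $K$ and $x$ a transcendence basis of $L/K$. Then $a_{\theta\wedge\dlog x}(Q)\ge m_Qa_\theta(P)$. Equality holds if the $x_i$ are units at $Q$ whose residues are algebraically independent over $\bC(P)$.
\end{enumerate}
\end{lem}
\begin{proof}
The form $\dlog u$ has at most a simple pole along $Q$, and under the stated condition its residue is nonzero. For (2), write $\theta$ as a unit times $\varpi^{a_\theta(P)}\dlog\varpi\wedge\dlog z$, where $\varpi$ is a uniformizer at $P$ and $z$ lifts a transcendence basis of $\bC(P)$. Then apply (1).
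\end{proof}

\subsection{Boundedness and positivity}
Besides \cite{BCHM} and the vanishing theorems, we use the following three results.

\begin{thm}[{\cite[Theorem 1.1]{Bir21}, \cite[Theorem 1.6]{Bir23}}]\label{birkar}
There is a positive integer $m=m(d)$ such that every $\frac12$-lc Fano variety $F$ of dimension $r\le d$ has $-mK_F$ very ample and $(-mK_F)^r\le C$. Moreover, rationally connected projective $\frac12$-lc $d$-folds with nef anticanonical divisor are bounded up to isomorphism in codimension one.
\end{thm}

\begin{thm}[{\cite{Kaw98}, \cite[Theorem 0.2]{Amb04}}]\label{cbf}
Let $f\colon V\to T$ be a contraction of normal projective varieties, and let $\Theta$ be a $\bQ$-divisor with $K_V+\Theta\sim_\bQ f^*D$. Assume that the generic fiber of $(V,\Theta)$ is the crepant pull-back of a klt pair under a birational morphism. On a resolution $T'\to T$ define the discriminant
\[
B_{T'}=\sum_P\Big(1-\inf_{Q\text{ over }P}\frac{a(Q,V,\Theta)}{m_Q}\Big)P.
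\]
If $T'$ is sufficiently high, then the pull-back of $D$ equals $K_{T'}+B_{T'}+M_{T'}$ with $M_{T'}$ nef.
\end{thm}

\begin{thm}[{\cite[Theorem 4.13]{Cam04}, \cite[Theorem 1.1]{Fuj}}]\label{wp}
Let $g\colon W\to T$ be a surjective morphism of smooth projective varieties, and let $(W,\Theta)$ be lc with $l(K_W+\Theta)$ Cartier for a positive integer $l$. Then $\mathcal E=g_*\OO_W(l(K_{W/T}+\Theta))$ is weakly positive. That is, for every ample divisor $A$ and integer $a>0$, there is $b>0$ such that $(\mathrm{Sym}^{ab}\mathcal E)^{**}(bA)$ is generated by global sections at the generic point.
\end{thm}

\subsection{Admissible varieties and heights}
The following class is suited to induction on the dimension.

\begin{definition}
A $\bQ$-factorial projective variety $X$ is \emph{$\epsilon$-admissible} if there are effective $\bQ$-divisors $\Delta_j$, $j\ge1$, such that $(X,\Delta_j)$ is $\epsilon$-lc and $K_X+\Delta_j\to0$ in $N^1(X)_\bR$. It is \emph{admissible} if this holds for some $\epsilon>0$.
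\end{definition}

An admissible variety is klt, and $-K_X$ is pseudo-effective.

A \emph{polarization} of a $d$-fold $X$ is a big and base-point free divisor $H$ on a resolution $\mu\colon X'\to X$. We identify $H$ with its pull-backs to higher models, so birational varieties have the same polarizations. For admissible $X$, put
\[
E_X=\sum_{Q\ \mu\text{-exceptional}}A_X(Q)\,Q,\qquad h(X,H)=\big(E_X+(d+1)H\big)\cdot H^{d-1}.
\]
We call $h(X,H)$ the \emph{height}. It does not depend on $X'$. If $\Exc(\mu)$ is the reduced exceptional divisor, then
\begin{equation}\label{three}
h(X,H)=\big((K_{X'}+(d+1)H)+\Exc(\mu)+(-\mu^*K_X)\big)\cdot H^{d-1}.
\end{equation}
Each of the three summands contributes a non-negative number. Indeed, the first is the ramification divisor of the morphism $X'\to\bP^d$ given by $d+1$ general sections of $H$.

\section{Polynomial birational boundedness}\label{sec3}
In this section we prove Theorems~\ref{mainlog}(1) and~\ref{mainhyp}(1).

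\subsection{Sketch of the proof}
As in \cite{Jia18} and \cite{CDHJS}, we pass to a Mori fibration and twist $-K_X$ by a divisor from the base. The size of the twist is governed by a log canonical threshold on the fiber. The difference is that we never embed the base. We carry through the induction only a polarization whose degree is bounded independently of $\epsilon$, and we show that its height changes linearly at each step.

The first step makes the fibers bounded independently of $\epsilon$.

\begin{prop}\label{reduce}
Let $X$ be $\epsilon$-admissible. Then $X$ is birational to a $\frac12$-lc and $\frac\epsilon2$-admissible variety $X_1$ such that $h(X,H)\le2h(X_1,H)$ for all polarizations $H$. Moreover, either $-K_{X_1}$ is nef, or there is a Mori fibration $X_1\to Z$ with $\dim Z>0$.
\end{prop}

Next we need estimates for the singularities of the fibers and of the base.

\begin{thm}\label{thresholds}
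Let $f\colon X\to Z$ be a Mori fibration of relative dimension $r$, with $X$ $\frac12$-lc and $\dim Z>0$. Let $\Delta$ be a $\bQ$-boundary such that $(X,\Delta)$ is $\epsilon$-lc and $K_X+\Delta\sim_\bQ f^*D$. Let $F$ be a general fiber, and let $Q$ be a divisor of $\bC(X)$ lying over a divisor $P$ of $\bC(Z)$.
\begin{enumerate}
\item $(F,\Delta|_F+tG)$ is klt whenever $0\le G\sim_\bQ-K_F$ and $0\le t\le c\epsilon^r$.
\item $a(Q,X,\Delta)\ge c\epsilon^{r+1}m_Q$.
\item Suppose that $r=1$ and the generic fiber has no rational point. If $1-\alpha$ is the largest coefficient of $\Delta|_F$, then $a(Q,X,\Delta)\ge c\epsilon^2m_Q/\alpha$.
\end{enumerate}
\end{thm}

Without the rates, (1) and (2) are theorems of Birkar \cite{Bir21,Bir23}. The case $r=1$ of (2) is due to B.~Chen \cite{Che22}, and toric estimates of Ambro and Chen are described in \cite{Che23}. Polynomial threshold estimates for sub-pairs, using finite maps to projective space, appear in \cite{BDY26}. We make no claim of priority for (1) and (2), but we prove them because we need these particular exponents.

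The main step is the following.

\begin{thm}\label{step}
Let $f\colon X\to Z$ be a Mori fibration between admissible varieties, with $X$ $\frac12$-lc of dimension $d$ and $\dim Z=n>0$. Let $k$ be a positive integer. Suppose that there are effective $\bQ$-divisors $\Delta_j$ such that
\begin{enumerate}
\item $K_X+\Delta_j\sim_\bQ f^*D_j$, where $D_j\to0$ in $N^1(Z)_\bR$, and
\item for each $j$ and a general fiber $F$, the pair $(F,\Delta_j|_F+\frac1kG)$ is klt whenever $0\le G\sim_\bQ-K_F$.
\end{enumerate}
Then for every polarization $H$ of $Z$ there is a polarization $H'$ of $X$ with
\[
H'^d\le CH^n\qquad\text{and}\qquad h(X,H')\le Ck\,h(Z,H).
\]
\end{thm}

These three statements are proved in Sections~\ref{s:reduce}--\ref{s:step} and combined in Section~\ref{s:main}.

\subsection{Proof of Proposition~\ref{reduce}}\label{s:reduce}
By \cite[Corollary 1.4.3]{BCHM}, there is a $\bQ$-factorial model $X_0\to X$ extracting exactly the divisors with $A_X<\frac12$. Let $T$ be their sum. Then $X_0$ is $\frac12$-lc, and $K_X$ pulls back to $K_{X_0}+\Theta$ with $\Theta\ge\frac12T$. In particular $-K_{X_0}$ is pseudo-effective.

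If $K_{X_0}$ is pseudo-effective, then $K_{X_0}\equiv0$ and we take $X_1=X_0$. Otherwise we run a $K_{X_0}$-MMP to a Mori fibration $X_1\to Z$; here $-K_{X_1}$ is ample if $Z$ is a point. In both cases $X_1$ is $\frac12$-lc.

Let $p\colon W\to X$ and $q\colon W\to X_1$ be a common resolution which dominates $X_0$ and carries $H$. Let $T_W$ be the strict transform of $T$. Then
\[
\Exc(p)\le\Exc(q)+T_W,\qquad -q^*K_{X_1}\ge-p^*K_X+\tfrac12T_W.
\]
Thus \eqref{three} gives $h(X,H)\le2h(X_1,H)$.

It remains to prove admissibility. Let $\Delta_j$ be as in the definition for $X$, and let $\Gamma_j$ be the push-forward to $X_1$ of its crepant pull-back to $W$. Every prime divisor on $X_1$ has $A_X\le1$, so $\Gamma_j\ge0$. Also $K_{X_1}+\Gamma_j\to0$. The divisor
\[
G_j=q^*(K_{X_1}+\Gamma_j)-p^*(K_X+\Delta_j)
\]
is $q$-exceptional and its class tends to zero, so its coefficients tend to zero.

Fix an effective Cartier divisor on $X_1$ whose pull-back contains $\Exc(q)$. Its log canonical threshold is positive. Hence there are positive rational numbers $s_j\to0$ with $\ord_EG_j\le s_jA_{X_1}(E)$ for all divisors $E$. For large $j$,
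\begin{align*}
a(E,X_1,(1-s_j)\Gamma_j)&=(1-s_j)\big(a(E,X,\Delta_j)-\ord_EG_j\big)+s_jA_{X_1}(E)\\
&\ge(1-s_j)\epsilon\ge\epsilon/2.
\end{align*}
So the boundaries $(1-s_j)\Gamma_j$ show that $X_1$ is $\frac\epsilon2$-admissible.\qed

\subsection{Proof of Theorem~\ref{thresholds}}
We shall approximate a valuation minimizing $a(Q)/m_Q$ by valuations with small $m_Q$.

\subsubsection{Setting}\label{discs}
Fix a function field $K$, a divisor $P$ of $K$ with uniformizer $\varpi$, and a top form $\theta$ with $a_\theta(P)=0$. Put $K_r=K(x_1,\dots,x_r)$. Let $V_r$ be the set of valuations $v=\ord_Q/m_Q$, where $Q$ is a divisor of $K_r$ over $P$. Write $m(v)=m_Q$ and $\lambda_r(v)=a_{\theta\wedge dx}(v)$.

We recall the description of $V_r$ by discs; see for instance \cite{APZ}. Put $y=x_r$. Every element of $V_r$ restricts to some $u\in V_{r-1}$. Fix an extension of $u$ to the algebraic closure $\overline{K_{r-1}}$. The elements of $V_r$ above $u$ are exactly the restrictions of the valuations
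\[
u_{\beta,\rho}\Big(\sum c_i(y-\beta)^i\Big)=\min_i\,(u(c_i)+i\rho),\qquad\beta\in\overline{K_{r-1}},\ \rho\in\bQ.
\]
Here $u_{\beta,\rho}$ depends only on the disc $D(\beta,\rho)=\{\gamma\mid u(\gamma-\beta)\ge\rho\}$. For a nonzero polynomial $g$, the function $\rho\mapsto u_{\beta,\rho}(g)$ is continuous and piecewise linear. Its left derivative is the number of roots of $g$ in the disc, counted with multiplicity. Lemma~\ref{dlog}(2), applied to $(y-\beta)/\varpi^\rho$ over a finite extension, gives
\begin{equation}\label{lambda}
\lambda_r(u_{\beta,\rho})=\lambda_{r-1}(u)+\rho.
\end{equation}

For a finite set $I$ put $v(I)=\min_{g\in I}v(g)$. A function $\phi\colon V_r\to\bQ$ has \emph{size at most $D$} if
\begin{equation}\label{size}
\phi(v)=\lambda_r(v)+b+\tfrac1q\big(v(J)-v(I)\big),
\end{equation}
where $b\in\bQ$, $q$ is a positive integer, and $I,J$ are nonempty finite sets of nonzero polynomials in $K[x_1,\dots,x_r]$ of degree at most $Dq$.

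An element of $\overline{K_r}$ has \emph{weight at most $e$} if it is integral over $K[x_1,\dots,x_r]$ and has value at least $-e$ under every extension of the valuation $-\deg$. Let $\Sigma$ be a nonempty finite Galois-stable set of nonzero elements of weight at most $e$. Its $i$-th elementary symmetric function $\sigma_i$ is a polynomial of degree at most $ie$. By the Newton polygon, for any extension of $v$,
\begin{equation}\label{symm}
v(\Sigma)=\min_i v(\sigma_i)/i.
\end{equation}
Taking powers of the $\sigma_i$, we can therefore write $v(\Sigma)=\frac1lv(I)$ for all $v$. Here $l$ is any sufficiently divisible positive integer, and $I$ consists of polynomials of degree at most $le$.

\subsubsection{Approximation of a minimizing valuation}

\begin{lem}\label{approx}
There is $C=C(r,D)$ with the following property. Let $\phi\colon V_r\to\bQ$ have size at most $D$ and attain a minimum $\delta$. Then there is $w\in\bQ^r$ such that, for all integers $p\ge1$ and all $w'\in\frac1p\bZ^r$, some $v'\in V_r$ satisfies
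\[
\phi(v')\le\delta+C|w'-w|_\infty,\qquad m(v')\mid ep\quad\text{for an integer }1\le e\le C.
\]
\end{lem}

\begin{proof}
We use induction on $r$, the case $r=0$ being trivial. Write $\phi$ as in \eqref{size}. After a general $\bC$-linear change of coordinates, the degree of each member of $I$ in $y=x_r$ equals its total degree. Its roots in $\overline{K_{r-1}}$ then have weight at most $1$.

Call a disc \emph{heavy} if it contains at least $q/2$ roots of some member of $I$, counted with multiplicity. We make three observations, valid for every $u\in V_{r-1}$.

(a) \emph{The function $\rho\mapsto\phi(u_{\beta,\rho})$ is $(1+D)$-Lipschitz.} This follows from \eqref{lambda} and the degree bound.

(b) \emph{Every disc $D(\beta,\rho)$ lies in a heavy disc $D(\beta,\rho_1)$ such that}
\[
0\le\rho-\rho_1\le2(\phi(u_{\beta,\rho})-\delta),\qquad\phi(u_{\beta,\rho_1})\le\phi(u_{\beta,\rho}).
\]
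Indeed, at a disc which is not heavy, the left derivative of $\phi$ in $\rho$ is at least $\frac12$. Since $\phi\ge\delta$, we reach a heavy disc by decreasing $\rho$ by at most the stated amount.

(c) \emph{A heavy disc contains an element $\gamma$ such that $u(K_{r-1}^*)$ has index at most $2D$ in $u(K_{r-1}(\gamma)^*)$.} To see this, let $g\in I$ have at least $q/2$ roots in the disc. Distinct conjugates of the disc under the decomposition group of $u$ are disjoint, so there are at most $2D$ of them. Let $\gamma$ be the mean of the roots of $g$ in the disc. It lies in the disc, as the residue characteristic is zero. It is fixed by the stabilizer of the disc. So it has degree at most $2D$ over the henselization of $K_{r-1}$, which has the same value group as $K_{r-1}$.

Now let the minimum be attained at $u^*_{\beta^*,\rho^*}$. By (b), this disc contains at least $l=\lceil q/2\rceil$ roots of some $g\in I$. List all the roots of $g$, with multiplicity, as $\beta_1,\dots,\beta_N$; thus $N\le Dq$. For $u\in V_{r-1}$ put $u_i=u_{\beta_i,\rho^*}$, and let $\psi(u)$ be the mean of the $l$ smallest numbers among $\phi(u_1),\dots,\phi(u_N)$. This is independent of the extension of $u$. We have $\psi\ge\delta$ and $\psi(u^*)=\delta$.

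We claim that $\psi$ has size at most $2D^2$. We can write $\psi(u)$ as
\[
\lambda_{r-1}(u)+b+\rho^*+\frac1{lq}\bigg(\min_{|S|=l}\Big(\sum_{i\in S}u_i(J)+\sum_{i\notin S}u_i(I)\Big)-\sum_{i=1}^Nu_i(I)\bigg).
\]
The number $u_i(J)$ is the minimum of $u$ on the nonzero elements $\varpi^{s\rho^*}(\partial_y^sg')(\beta_i)$, where $g'\in J$, $s\ge0$, and all determinations of $\varpi^{s\rho^*}$ are allowed. These elements have weight at most $Dq$. The same holds for $I$. So each of the two terms in the large bracket is the minimum of $u$ on a finite Galois-stable set of elements of weight at most $NDq\le2D^2lq$. The claim follows from \eqref{symm}.

The induction hypothesis for $\psi$ gives $w_0\in\bQ^{r-1}$. Put $w=(w_0,\rho^*)$. Given $w'=(w_0',\rho')\in\frac1p\bZ^r$, let $\eta=|w'-w|_\infty$. There is $u\in V_{r-1}$ with $\psi(u)\le\delta+C\eta$ and $m(u)\mid ep$, where $e\le C$. Hence $\phi(u_i)\le\delta+C\eta$ for some $i$.

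By (b) there is a heavy disc $D(\gamma,\rho_1)$ with $|\rho_1-\rho^*|\le2C\eta$ and $\phi(u_{\gamma,\rho_1})\le\delta+C\eta$. Choose its center $\gamma$ as in (c), and put $v'=u_{\gamma,\rho'}|_{K_r}$. By (a),
\[
\phi(v')\le\delta+C\eta+(1+D)(2C+1)\eta.
\]
The value group of $v'$ lies in $u(K_{r-1}(\gamma)^*)+\bZ\rho'$. So $m(v')\mid ee'p$ for some $e'\le2D$.
\end{proof}

\begin{lem}\label{key}
Let $L/K_r$ be an extension of degree at most $D$. Let $\omega=g^{-1}(\theta\wedge dx)^q$, where $g\in L^*$ has weight at most $Dq$. If $a_\omega(Q)\ge\epsilon$ for all divisors $Q$ of $L$ over $P$, then
\[
a_\omega(Q)\ge c(r,D)\,\epsilon^{r+1}m_Q
\]
for all such $Q$.
\end{lem}

\begin{proof}
We first check that $a_\omega(Q)/m_Q$ attains a minimum. Choose a morphism $f\colon W\to T$ of smooth projective models of $L\supset K$, with $P\subset T$, such that $\dv\omega$ and $f^*P$ are supported on a simple normal crossing divisor. A component of $-\frac1q\dv\omega$ meeting the fiber over the generic point of $P$ has coefficient at most $1$. Otherwise, repeatedly blowing up its intersection with that fiber would give $Q$ over $P$ with $a_\omega(Q)<0$.

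Let $\delta$ be the least value of $a_\omega(Q)/m_Q$ on the components of $f^*P$ dominating $P$. Then $(W,-\frac1q\dv\omega+\delta f^*P)$ is sub-lc over the generic point of $P$. So $\delta$ is the minimum over all $Q$.

For $v\in V_r$, let $\phi(v)$ be the least value of $a_\omega$ on the extensions of $v$ to $L$. If the $g_i$ are the conjugates of $g$, then
\[
\phi(v)=\lambda_r(v)+\frac1q\Big(\min_iv\Big(\prod_{s\ne i}g_s\Big)-v\Big(\prod_sg_s\Big)\Big).
\]
By \eqref{symm}, $\phi$ has size at most $D^2$. Its minimum is $\delta$. Take $w$ from Lemma~\ref{approx}.

For an integer $M\ge1$, Dirichlet's theorem gives $1\le p\le M^r$ and $w'\in\frac1p\bZ^r$ with $|w'-w|_\infty\le1/(pM)$. Extending the resulting $v'$ suitably to $L$, we obtain a divisor $Q'$ with $m_{Q'}\le Cp$ and
\[
\epsilon\le a_\omega(Q')=m_{Q'}\phi(v')\le C(M^r\delta+1/M),
\]
where $C=C(r,D)$. Now take $M=\lceil2C/\epsilon\rceil$.
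\end{proof}

\subsubsection{The three estimates}
The following remark produces forms as in Lemma~\ref{key}. Let $F$ be a normal projective $r$-fold over a field of characteristic zero. Let $s_0,\dots,s_r$ be sections of an ample line bundle without common zeros, and put $x_i=s_i/s_0$. They define a finite map to $\bP^r$, so $\dv(dx)\ge-(r+1)\dv(s_0)$. Therefore, if $\omega$ is a $q$-canonical form with $\dv_F\omega\le0$, then $(dx)^q/\omega$ has weight at most $(r+1)q$.

\begin{proof}[Proof of Theorem~\ref{thresholds}]
(2) Move $D$ in its $\bQ$-linear equivalence class so that $\ord_PD=0$. Choose a $q$-canonical form $\omega$ with $\dv_X\omega=q(f^*D-\Delta)$. Then $a_\omega=a(\,\cdot\,,X,\Delta)$ on divisors over $P$. Apply the remark to the generic fiber over $K=\bC(Z)$, using sections of $-mK$ as in Theorem~\ref{birkar}. Lemma~\ref{key} gives the assertion.

(1) Write $\Delta_F=\Delta|_F$. Suppose that $a(E,F,\Delta_F+tG)\le0$ with $t\le1$. Then $\ord_EG>0$, and $\Theta=\Delta_F+G$ satisfies $\ord_E\Theta\ge A_F(E)$. The multiplier ideal $\mathcal J=\mathcal J(F,2\Theta)$ thus has
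\[
\ord_E\mathcal J\ge2\ord_E\Theta-A_F(E)\ge\ord_EG.
\]
By Nadel vanishing and Castelnuovo--Mumford regularity, $\mathcal J\otimes\OO_F(-(r+4)mK_F)$ has a nonzero section $s_1$. Add general sections $s_0,s_2,\dots,s_r$ of $-(r+4)mK_F$.

The divisor $E$ lies over the point $x_1=0$ of $K=\bC(x_1)$, with $m_E\ge\ord_EG$. Apply the remark to a form with divisor $-q\Delta_F$, and then Lemma~\ref{key} in relative dimension $r-1$. We get $a(E,F,\Delta_F)\ge c\epsilon^r\ord_EG$, whence $t\ge c\epsilon^r$. Decreasing $c$ proves (1).

(3) We have $\alpha\ge\epsilon$, and by (2) we may assume $\alpha<\frac14$. A point of the generic fiber with coefficient $1-\alpha$ has degree at most $2$, hence exactly $2$. Over its residue field $K'$, the generic fiber is $\bP^1$, with a coordinate $y$ in which this point becomes $\{0,\infty\}$. The form used in (2) is then
\[
\omega=\sigma^{-1}(\theta\wedge\dlog y)^q,
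\]
where $\sigma\in K'[y^{\pm1}]$ has all its exponents in $[-\alpha q,\alpha q]$.

Write an extension of $\ord_Q/m_Q$ as $u_{\beta,\rho}$, and let $\eta=u_{\beta,\rho}(y)\le\rho$. Then $u_{\beta,\eta}=u_{0,\eta}$. For $\eta\le\rho'\le\rho$ we have
\[
a_\omega(u_{\beta,\rho'})=\rho'-\eta-u_{\beta,\rho'}(\sigma)/q,
\]
which has slope at least $1-2\alpha>0$ in $\rho'$. Hence
\[
a(Q,X,\Delta)/m_Q\ge\phi(\eta):=a_\omega(u_{0,\eta})=-u_{0,\eta}(\sigma)/q.
\]
The function $\phi$ is $\alpha$-Lipschitz. Put $M=\lceil4\alpha/\epsilon\rceil\le5\alpha/\epsilon$. Choose $1\le p\le M$ and $\eta'\in\frac1p\bZ$ with $|\eta'-\eta|\le1/(pM)$. The values of $u_{0,\eta'}$ on $\bC(X)^*$ lie in $\frac1{2p}\bZ$. Therefore
\[
\epsilon\le2p\,\phi(\eta')\le2M\phi(\eta)+\epsilon/2,
\]
and $\phi(\eta)\ge\epsilon^2/(20\alpha)$.
\end{proof}

\subsection{Proof of Theorem~\ref{step}}\label{s:step}

\subsubsection{Setting}
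Let $r=d-n$, and let $\nu\colon Z'\to Z$ be a resolution carrying $H$. Let $Y$ be the normalization of the main component of $X\times_ZZ'$. Let $X'\to Y$ be a resolution, which we replace by a higher one when necessary. It has morphisms $\mu\colon X'\to X$ and $f'\colon X'\to Z'$. We omit pull-backs from the notation when no confusion can arise. Put
\[
h=h(Z,H),\qquad\kappa=-\nu^*K_Z\cdot H^{n-1},\qquad N=-K_X-kf^*K_Z.
\]
By \eqref{three}, $0\le\kappa\le h$. The divisor $N$ is integral, since no divisor of $X$ maps into the singular locus of $Z$.

For a transcendence basis $x$ of $\bC(X)/\bC(Z)$, put
\[
R_x=\dv_X(\theta\wedge\dlog x)-f^*\dv_Z\theta,
\]
where $\theta$ is any nonzero top form of $\bC(Z)$. For $Q$ over $P$, Lemma~\ref{dlog}(2) says that
\begin{equation}\label{R}
A_X(Q)-m_QA_Z(P)+\ord_QR_x\ge0,
\end{equation}
with equality if the $x_i$ are units at $Q$ with algebraically independent residues over $\bC(P)$. In particular the vertical coefficients of $R_x$ on $X$ are non-negative. Its horizontal coefficients are at least $-1$, and they are non-negative where all the $x_i$ are units.

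\begin{lem}\label{basechange}
If a prime divisor $Q$ on $Y$ dominates a prime divisor $P$ on $Z'$, then $A_X(Q)\le m_QA_Z(P)$.
\end{lem}
\begin{proof}
Let $\xi$ be the generic point of the center of $Q$ on $X$. As $Y\to X\times Z'$ is finite, $\bC(Q)$ is algebraic over the compositum of $\bC(\xi)$ and $\bC(P)$. So there are units $x_1,\dots,x_r$ of $\OO_{X,\xi}$ whose residues at $Q$ are algebraically independent over $\bC(P)$. Then $R_x$ is effective near $\xi$, and equality holds in \eqref{R}.
\end{proof}

\subsubsection{Construction of the polarization}
Here weak positivity takes the place of the bound on lengths of extremal rays used in \cite{Jia18,CDHJS}.

\begin{lem}\label{free}
For every ample $\bQ$-divisor $A$ on $Z$, the stable base locus of $N+f^*A$ does not dominate $Z$.
\end{lem}
\begin{proof}
Put $\Theta=(1+\frac1k)\Delta_j$. By assumption $(X,\Theta)$ is klt over the generic point of $Z$, and
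\[
K_X-f^*K_Z+\Theta\sim_\bQ\tfrac1kN+(1+\tfrac1k)f^*D_j.
\]
Take a log resolution $W$ of $(X,\Theta)$ which maps to $Z'$. Let $\Theta_W$ be the horizontal part of the positive part of the crepant boundary. Apply Theorem~\ref{wp} to $(W,\Theta_W)\to Z'$, with $l$ sufficiently divisible and with an ample divisor $A'$ on $Z'$. The generic stalk of $\mathcal E$ is the space of sections of $l(K_X+\Theta)$ on the generic fiber of $f$. These sections have no base points.

Let $U\subset Z$ be the open set over which $\nu$ is an isomorphism and $\mathcal E$ is locally free. The sections supplied by Theorem~\ref{wp} give sections of
\[
abl(K_X-f^*K_Z+\Theta)+bf^*\nu_*A'
\]
on $f^{-1}(U)$ without common zeros on the generic fiber. They extend to $X$, since the complement of $f^{-1}(U)$ has codimension at least two. To finish, choose $j$, and then $a$, so large that $\frac1kA-(1+\frac1k)D_j-\frac1{al}\nu_*A'$ is ample.
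\end{proof}

With $m$ as in Theorem~\ref{birkar}, define
\[
\Lambda=\mu^*(K_X+(m+1)N)+f'^*(E_Z+(n+1)H).
\]
This is the pull-back of a $\bQ$-Cartier divisor on $Y$. On the generic fiber $F_\eta$ of $f$ it gives $-mK_{F_\eta}$.

\begin{lem}\label{sections}
There are $s_0,\dots,s_r\in\bC(X)^*$ and an open set $U'\subset Z'$, with complement of codimension at least two, such that the divisors $S_i=\dv(s_i)+\Lambda$ are effective over $U'$ and have no common point on the generic fiber.
\end{lem}
\begin{proof}
Since $H$ is big, $H-2\nu^*A$ is $\bQ$-effective for some ample $\bQ$-divisor $A$. Resolve the base locus of a multiple of $(m+1)N+f^*A$. By Lemma~\ref{free}, the fixed part is vertical and the moving part is big on the generic fiber. So there is a vertical $\bQ$-divisor $T\ge0$ on $X'$ such that
\[
M=(m+1)\mu^*N+H-T
\]
is nef and big. We may assume that its fractional part has simple normal crossing support.

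Let $g\colon X'\to\bP^n$ be given by $n+1$ general sections of $H$. By Kawamata--Viehweg vanishing, $g_*\OO_{X'}(K_{X'}+\lceil M\rceil+nH)$ is $0$-regular, hence globally generated. As $F_\eta$ is klt, the generic stalk of this sheaf is $H^0(F_\eta,-mK_{F_\eta})$. Thus $r+1$ general global sections $s_i$ have no common zero on $F_\eta$.

Since $N$ is integral,
\[
K_{X'}+\lceil M\rceil+nH\le\mu^*(K_X+(m+1)N)+E_X+(n+1)H.
\]
Let $Q$ be a prime divisor on $Y$ whose image in $Z'$ has codimension at most one. If $Q$ is exceptional over $X$, then it dominates a $\nu$-exceptional divisor. So Lemma~\ref{basechange} gives $\ord_QE_X\le\ord_Qf'^*E_Z$, and $\ord_QS_i\ge0$ in all cases. Each $S_i$ is a pull-back from $Y$, so it is effective over a suitable $U'$.
\end{proof}

We may assume that $(s_0:\dots:s_r)$ is a morphism $X'\to\bP^r$. Let $L$ be the pull-back of a hyperplane. Let $\Phi$ be the componentwise minimum of the $S_i$. Then $\Lambda\sim_\bQ L+\Phi$, and $\Phi$ is effective over $U'$. Our polarization is $H'=H+L$. It satisfies
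\begin{equation}\label{degree}
0<H'^d=\tbinom dn(H^n)(-mK_F)^r\le CH^n.
\end{equation}

\subsubsection{Discrepancies of the new divisors}

\begin{lem}\label{newdiv}
Let $Q$ be a $\mu$-exceptional prime divisor with $Q\cdot H'^{d-1}>0$. Then $Q$ dominates a prime divisor $P$ on $Z'$, and
\[
A_X(Q)\le\ord_Q\big(f'^*E_Z+(r+1)\Phi\big).
\]
\end{lem}
\begin{proof}
The image of $Q$ in $Z'\times\bP^r$ is a divisor. Over the generic point of $Z$, the map $X'\to Z'\times\bP^r$ factors through $X$, so $Q$ is not horizontal. Its image is therefore of the form $P\times\bP^r$. Thus the functions $x_i=s_i/s_0$ are units at $Q$ with algebraically independent residues over $\bC(P)$. All the $S_i$ have the same coefficient $b=\ord_Q\Phi$ along $Q$.

Suppose first that $P$ is $\nu$-exceptional. Consider the $\bQ$-Cartier divisor $R_x+\sum S_i$ on $Y$. Its horizontal coefficients are non-negative. So are its coefficients along the divisors dominating $P$, by \eqref{R} and Lemmas~\ref{basechange} and~\ref{sections}. It is therefore effective over the generic point of $P$, and $\ord_QR_x\ge-(r+1)b$. The equality in \eqref{R} now gives
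\[
A_X(Q)\le m_QA_Z(P)+(r+1)b.
\]

Suppose next that $P$ is not $\nu$-exceptional. Let $\xi$ be the generic point of the center of $Q$ on $X$. Near $\xi$ we have $Y=X$, and the $S_i$ are effective integral divisors on $X$. If $b=0$, then the $x_i$ are units at $\xi$, so $\bC(\xi)$ has transcendence degree at least $n-1+r=d-1$. This is impossible, since $Q$ is exceptional. Hence $b>0$.

Let $u$ be a local equation of a multiple of $S_0$ at $\xi$, and let $z$ lift a transcendence basis of $\bC(P)$. The form $\omega=\dlog u\wedge\dlog z\wedge\dlog x$ has $a_\omega(Q)=0$ by Lemma~\ref{dlog}(1). It also has $\dv_X\omega\ge-\sum S_i$ near $\xi$. So $A_X(Q)\le(r+1)b$.
\end{proof}

\subsubsection{Boundedness of the height}

\begin{lem}\label{volume}
$\Lambda\cdot L^r\cdot H^{n-1}\le Ckh$.
\end{lem}
\begin{proof}
Let $\Gamma\subset Z'$ be the intersection of $n-1$ very general members of $|H|$, and put $V=f'^{-1}(\Gamma)$. Both are smooth and irreducible, and $\Gamma\subset U'$. Write $F'$ for the class of a fiber of $V\to\Gamma$. The divisor $N|_V$ is non-negative on vertical curves because $-K_X$ is $f$-ample. It is non-negative on horizontal curves by Lemma~\ref{free}. So $N|_V$ is nef, and so is
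\begin{equation}\label{LV}
\Lambda|_V\equiv mN|_V+(k\kappa+h)F'.
\end{equation}

We claim that $s\le k\kappa$ whenever $s\in\bQ$ and $-\mu^*K_X|_V-sF'$ is big. Choose an effective $\bQ$-divisor $G$ on $V$ which is $\bQ$-linearly equivalent to $-\mu^*K_X|_V$ minus the pull-back of a divisor of degree $s$. Write $K_{X'}+\Xi=\mu^*K_X$, and put
\[
\Theta=\big(\Xi+(1-\tfrac1k)\mu^*\Delta_j\big)|_V+\tfrac1kG.
\]
On a general fiber, $G$ is the pull-back of an effective divisor $\bQ$-linearly equivalent to $-K_F$. By assumption (2), Theorem~\ref{cbf} applies to $(V,\Theta)\to\Gamma$. Since $K_{V/\Gamma}=K_{X'/Z'}|_V$, it gives
\[
\deg B_\Gamma\le-K_{Z'}\cdot\Gamma+(1-\tfrac1k)\nu^*D_j\cdot\Gamma-\tfrac sk.
\]

For a lower bound, note that $\Theta\ge\Xi|_V$. Consider the finitely many prime divisors $P$ on $Z'$ which are $\nu$-exceptional or are images of components of $\Xi$. The curve $\Gamma$ meets them transversally at general points. Lemma~\ref{basechange}, applied to any prime divisor on $Y$ dominating $P$, shows that $B_\Gamma$ has coefficient at least $1-A_Z(P)$ at each point of $P\cap\Gamma$. At all other points its coefficient is non-negative. Hence
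\[
\deg B_\Gamma\ge(\nu^*K_Z-K_{Z'})\cdot\Gamma=-\kappa-K_{Z'}\cdot\Gamma.
\]
Letting $j\to\infty$ proves the claim.

It follows that $N|_V-sF'$ is not big for $s>2k\kappa$. Siu's criterion \cite[Theorem 2.2.15]{Laz} then gives
\[
(N|_V)^{r+1}\le2(r+1)k\kappa(-K_F)^r.
\]
By \eqref{LV}, $(\Lambda|_V)^{r+1}\le Ckh$. Finally, $\Lambda|_V$ and $L|_V$ are nef and $(\Lambda-L)|_V$ is $\bQ$-effective, so $\Lambda|_V\cdot(L|_V)^r\le(\Lambda|_V)^{r+1}$.
\end{proof}

We can now finish the proof of Theorem~\ref{step}. Vertical divisors have zero intersection with $H^n$, and divisors mapping into $Z'\setminus U'$ have zero intersection with $H^{n-1}$. So Lemma~\ref{newdiv} gives
\[
E_X\cdot H'^{d-1}\le C\,(f'^*E_Z+\Phi)\cdot L^r\cdot H^{n-1}.
\]
Here $f'^*E_Z\cdot L^r\cdot H^{n-1}\le(-mK_F)^rh$. Also $\Phi\cdot L^r=\Lambda\cdot L^r$, because $L^{r+1}=0$. Lemma~\ref{volume} and \eqref{degree} now give $h(X,H')\le Ckh$.\qed

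\subsection{Proof of Theorems~\ref{mainlog}(1) and~\ref{mainhyp}(1)}\label{s:main}

\begin{lem}\label{base}
Let $f\colon X\to Z$ be a Mori fibration with $X$ $\epsilon$-admissible and $\dim Z>0$. Then there are $\epsilon$-lc pairs $(X,\Delta_j)$ with $K_X+\Delta_j\sim_\bQ f^*D_j$ and $D_j\to0$. Suppose that such a sequence satisfies $a(Q,X,\Delta_j)\ge\delta m_Q$ for all $j$ and all $Q$ over divisors of $\bC(Z)$, where $0<\delta\le1$. Then $Z$ is $\frac\delta2$-admissible.
\end{lem}
\begin{proof}
Start with $\Delta_j$ as in the definition. Then $\Delta_j\equiv-(1+s_j)K_X$ over $Z$, with rational numbers $s_j\to0$. Fix an ample divisor $A$ on $Z$ such that $f^*A-K_X$ is ample. If $s_j\ge0$, divide $\Delta_j$ by $1+s_j$. If $s_j<0$, add a general member of the $\bQ$-linear system of $-s_j(f^*A-K_X)$. This proves the first assertion.

For the second, apply Theorem~\ref{cbf} on a high log resolution $\nu\colon Z'\to Z$. The coefficients of $B_{Z'}$ are at most $1-\delta$, and $\nu_*B_{Z'}\ge0$. Choose an exceptional $\bQ$-divisor $T\ge0$ with $\nu^*A-T$ ample. For a small rational number $0<\eta_j<1/j$, take a general effective $G\sim_\bQ M_{Z'}+\eta_j(\nu^*A-T)$. Then $B_{Z'}+\eta_jT+G$ is the crepant pull-back of a boundary $\Gamma_j$ on $Z$. The pair $(Z,\Gamma_j)$ is $\frac\delta2$-lc, and $K_Z+\Gamma_j\sim_\bQ D_j+\eta_jA$.
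\end{proof}

\begin{thm}\label{height}
Every rationally connected $\epsilon$-admissible $d$-fold $X$ has a polarization $H$ with $H^d\le C$ and $h(X,H)\le C\epsilon^{-(2^{d-1}-1)}$.
\end{thm}
\begin{proof}
We use induction on $d$. By Proposition~\ref{reduce} we may replace $X$ by $X_1$.

Suppose that $-K_X$ is nef; this includes the case $d=1$. By Theorem~\ref{birkar}, $X$ is isomorphic in codimension one to a variety with a very ample divisor $H$ of bounded degree. Then $E_X\cdot H^{d-1}=0$, so $h(X,H)\le C$.

Otherwise there is a Mori fibration $X\to Z$ with $n=\dim Z>0$ and $r=d-n$. The base $Z$ is rationally connected. It is $c\epsilon^{r+1}$-admissible, by Lemma~\ref{base} and Theorem~\ref{thresholds}(2). By Theorem~\ref{thresholds}(1), we may apply Theorem~\ref{step} with $k\le C\epsilon^{-r}$. Using the induction hypothesis on $Z$, we get a polarization of bounded degree and of height at most
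\begin{equation}\label{exponent}
C\epsilon^{-r}\epsilon^{-(r+1)(2^{n-1}-1)}=C\epsilon^{-((r+1)2^{n-1}-1)}.
\end{equation}
This suffices, since $r+1\le2^r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainlog}(1)]
After a small $\bQ$-factorialization, $X$ is $\epsilon$-admissible. Indeed, approximate $B$ from below by rational boundaries, and add general members of ample rational classes converging to $-(K_X+B)$.

Take $H$ on $X'$ from Theorem~\ref{height}, and put $h=h(X,H)$. Let $X'\to Y\to\bP^d$ be the Stein factorization of the morphism given by $d+1$ general sections of $H$. Then $\deg\pi=H^d\le C$. By \eqref{three}, both the ramification divisor and the sum of the contracted divisors have degree at most $h$.

Write the crepant boundary on $X'$ as $B^+-B^-$, with $B^\pm\ge0$ having no common component. We have $B^-\le E_X$. Since $-(K_X+B)$ is nef,
\[
(B^+-B^-)\cdot H^{d-1}\le-K_{X'}\cdot H^{d-1}\le(d+1)H^d.
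\]
Hence $\|B_Y\|=(B^++B^-)\cdot H^{d-1}\le2h$.
\end{proof}

\begin{lem}\label{primitive}
If $X$ is admissible, then $\bdeg(X)\le2h(X,H)$ for every polarization $H$.
\end{lem}
\begin{proof}
Let $\pi\colon X'\to\bP^d$ be given by general sections of $H$. By vanishing and regularity, $\pi_*\OO_{X'}(K_{X'}+(d+1)H)$ is globally generated. So the ratio $y$ of two general sections of $K_{X'}+(d+1)H$ separates the points of a general fiber of $\pi$.

Thus $(\pi,y)$ maps $X'$ birationally onto a hypersurface in $\bP^d\times\bP^1$. Its equation has degree $H^d$ in $y$, and degree at most $(K_{X'}+(d+1)H)\cdot H^{d-1}$ in the other variables. Both numbers are at most $h(X,H)$. Passing to an affine chart proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainhyp}(1)]
We prove the bound for all rationally connected $\epsilon$-admissible $X$, by induction on $d$. If $d=2$, then $X$ is rational. Let $d\ge3$. As in the proof of Theorem~\ref{height}, we may assume that $X$ is $\frac12$-lc and has a Mori fibration $X\to Z$ of relative dimension $r$, with $n=\dim Z>0$.

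If $r\ge2$, then $r+1<2^r$, so the exponent in \eqref{exponent} is at most $2^{d-1}-2$. We conclude by Lemma~\ref{primitive}.

Suppose that $r=1$ and the generic fiber has a rational point. Then $X$ is birational to the cone over any hypersurface model of $Z$. As $Z$ is $c\epsilon^2$-admissible, induction gives $\bdeg(X)\le C\epsilon^{-2(2^{d-2}-2)}$, which is enough.

In the remaining case, take $\Delta_j$ from Lemma~\ref{base}. Let $1-\alpha_j$ be its largest coefficient on a general fiber. Passing to a subsequence, we may assume that $\alpha\le\alpha_j\le2\alpha$ for some $\alpha\in[\epsilon,1]$. The general fiber is $\bP^1$, so Theorem~\ref{step} applies with $k=\lceil3/\alpha\rceil$. By Theorem~\ref{thresholds}(3), $Z$ is $(c\epsilon^2/\alpha)$-admissible.

Put $e=2^{d-2}-1\ge1$. Theorems~\ref{height} and~\ref{step} give a polarization of $X$ of height at most
\[
C\alpha^{-1}(\alpha/\epsilon^2)^e\le C\epsilon^{-2e}=C\epsilon^{-(2^{d-1}-2)}.
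\]
Lemma~\ref{primitive} completes the proof.
\end{proof}

\section{Optimality of the exponents}\label{sec4}
In this section we prove Theorems~\ref{mainlog}(2) and~\ref{mainhyp}(2). The examples are built on the Sylvester-type sequences familiar from extremal toric varieties, as in \cite{Amb16}. The use of conic bundles with large discriminant to obtain unboundedness goes back to Lin \cite{Lin03}.

\subsection{Some polytopes}
For a polytope $\Pi\subset\bR^n$ put $\phi_\Pi(v)=\max_{x\in\Pi}(-\langle x,v\rangle)$. Fix integers $n\ge2$ and $k\ge8$. Define $k_1=k$ and $k_{i+1}=k_i(k_i+1)$, and put
\[
v_j=(k_1,\dots,k_{j-1},-1,0,\dots,0)\quad(1\le j\le n),\qquad v_{n+1}=(k_1,\dots,k_n).
\]
These vectors positively span $\bR^n$, as one sees by induction after dividing by $\bR v_1$. Let
\[
\Pi=\{x\mid\langle x,v_j\rangle\ge-1\text{ for all }j\}.
\]

\begin{lem}\label{sylvester}
$\phi_\Pi(p)\ge1/k$ for all nonzero $p\in\bZ^n$.
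\end{lem}
\begin{proof}
Define $g_{n+1}=0$ and $g_i(p)=\max\{p_i/k_i,\ (k_i+1)g_{i+1}(p)-p_i\}$. These functions are convex, positively homogeneous, and non-negative. One checks that $g_1(v_j)=1$ for all $j$. As $\phi_\Pi$ is the gauge of the convex hull of the $v_j$, it follows that $g_1\le\phi_\Pi$.

By descending induction, $g_i(p)\ge1/k_i$ whenever $(p_i,\dots,p_n)\ne0$. This is clear if $p_i\neq0$. If $p_i=0$, then $g_i(p)\ge(k_i+1)/k_{i+1}=1/k_i$.
\end{proof}

Put $e_i=k_1\cdots k_{i-1}$, so that $e_1=1$ and $e_n\ge k^{2^{n-1}-1}$. For $s\in\{1,k\}$, let $\Pi_s$ be the convex hull of the origin and the box
\[
s(e_1,\dots,e_{n-1},0)+[0,8]^{n-1}\times[0,se_n].
\]
We have $\phi_{\Pi_s}(v_1)=s+8$. Since $e_j=k_{j-1}e_{j-1}$, we have $\phi_{\Pi_s}(v_j)\le8$ for $j\ge2$. Therefore
\begin{equation}\label{contain}
0\le\phi_{\Pi_s}\le(s+8)\phi_\Pi.
\end{equation}

On a toric variety, write $D(\phi)=\sum\phi(v)D_v$, where $v$ runs over the primitive ray generators and $D_v$ is the corresponding divisor. Let $Z$ be a smooth projective toric $n$-fold dominating $(\bP^1)^n$ and the toric varieties of $\Pi$ and $\Pi_s$. Let $u_1,\dots,u_n$ be its torus coordinates, and let $\Sigma$ be a general fiber of $u_n\colon Z\to\bP^1$. Comparison with the divisor of multidegree $(8,\dots,8,se_n)$ on $(\bP^1)^n$ shows that
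\begin{equation}\label{pencil}
|4K_Z+D(\phi_{\Pi_s})-(se_n-8)\Sigma|\ne\emptyset.
\end{equation}

\subsection{Proof of Theorem~\ref{mainlog}(2)}
For $d=1$ any $\epsilon$-lc log Calabi--Yau pair on $\bP^1$ will do. Otherwise take $n=d$, $s=1$, and $k=\lfloor1/\epsilon\rfloor$. Let $G$ be $\frac1l$ times a general member of $|lD(\phi_\Pi)|$, for a sufficiently divisible $l\ge3$. Put
\[
B_Z=G+D(1-\phi_\Pi).
\]
Then $K_Z+B_Z\sim_\bQ0$. The sub-pair $(Z,B_Z)$ is log smooth, with coefficients at most $1-\frac1k$ by Lemma~\ref{sylvester}. The rays of the toric variety $X$ of $\Pi$ pass through the $v_j$. So the push-forward $B$ of $B_Z$ to $X$ is effective, and $(X,B)$ is an $\epsilon$-lc log Calabi--Yau pair.

Given $\pi\colon Y\to\bP^d$, let $W$ be a common resolution of $Y$ and $Z$. Let $H$ be the pull-back of a hyperplane, and $G_W$ the strict transform of $G$. The pair $(Z,\frac94G)$ is canonical. So \eqref{contain} and \eqref{pencil} give
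\[
(4K_W+9G_W)\cdot H^{d-1}\ge(e_d-8)\,\Sigma\cdot H^{d-1}\ge e_d-8.
\]
The class of $K_W$ is minus that of the crepant boundary. Hence both $K_W\cdot H^{d-1}$ and $G_W\cdot H^{d-1}$ are at most $\|B_Y\|$. We conclude that $\|B_Y\|\ge(k^{2^{d-1}-1}-8)/13$.\qed

\subsection{An inequality for conic bundles}
The next lemma is a version of the Noether--Fano inequality behind Sarkisov's rigidity theorem \cite{Sar82}. We prove it directly.

\begin{lem}\label{NF}
Let $Z$ be a smooth projective variety, $K=\bC(Z)$, and $\Delta\subset Z$ a smooth prime divisor. Let $a,b\in K^*$. Assume that $\ord_\Delta b=1$, and that $a$ is a unit at $\Delta$ whose residue is not a square. Let $f\colon W\to Z$ be a smooth projective model of the conic $y_1^2-ay_2^2=b$. If $H$ is big and base-point free on $W$, then
\[
K_W+H-f^*(K_Z+\tfrac14\Delta)
\]
is $\bQ$-linearly equivalent to an effective divisor.
\end{lem}

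\begin{proof}
The conic has no $K$-point, so $H$ has even degree $2q>0$ on it. Take general members $H_0,H_1\in|H|$. They are irreducible and horizontal, and they are disjoint on the generic fiber. Choose relative $q$-canonical forms $\sigma_i$ with divisor $-H_i$ on the generic fiber, scaled so that $\dv_W(\sigma_0/\sigma_1)=H_1-H_0$.

In a coordinate $z$ on the conic over $\overline K$, write $\sigma_i=(dz)^q/S_i(z)$, and regard $S_i$ as a binary form of degree $2q$. The resultant $R$ of $S_0$ and $S_1$ is invariant under $\mathrm{SL}_2(\overline K)$. It is therefore independent of $z$, and it lies in $K^*$.

Fix a nonzero top form $\theta$ of $K$. It suffices to prove that
\[
\Xi=\tfrac1q\big(\dv_W(\theta^q\sigma_0)+H_0\big)+f^*\big(\tfrac1{4q^2}\dv R-\dv\theta-\tfrac14\Delta\big)
\]
is effective, since $\Xi\sim_\bQ K_W+\frac1qH-f^*(K_Z+\frac14\Delta)$. Its horizontal coefficients vanish.

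Let $Q$ be a vertical prime divisor on $W$, lying over a divisor $P$ of $K$. Put $v=\ord_Q$, and let $u$ be an extension of $v|_K$ to $\overline K$. The number
\[
\lambda=a_{\theta^q\sigma_i}(Q)-m_Qa_\theta(P)
\]
is the same for $i=0,1$. With $\gamma=\lambda+v(R)/(4q^2)$, we have
\[
\ord_Q\Xi=\gamma+m_Q\,a(P,Z,\tfrac14\Delta)-1.
\]
Choose $z$ so that $v$ is the restriction of $u_{0,0}$, in the notation of Section~\ref{discs}. Then $u_{0,0}(S_i)=-q\lambda$. The resultant has total degree $4q$ in the coefficients, so $\gamma\ge0$. Now $a(P,Z,\frac14\Delta)$ is at least $1$ if $P\ne\Delta$, and equals $\frac34$ if $P=\Delta$. It remains to prove that $\gamma\ge\frac14$ when $P=\Delta$ and $m_Q=1$.

In this case $v|_K$ has a unique extension to $K'=K(\sqrt a)$. The function $y=y_1+\sqrt a\,y_2$ is a coordinate on the conic over $K'$, and its conjugate is $b/y$. Let $v'$ be an extension of $v$ to $K'(y)$, and $v''$ its conjugate. They are unramified over $v$, because $a$ is a unit. So $v'(y)$ and $v''(y)$ are integers with sum $1$, and they differ by at least $1$.

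Both valuations are given by discs over $u$. We can choose $z$ so that they are the restrictions of $u_{0,0}$ and $u_{0,\rho}$, with $\rho\ge0$. Since $y$ has degree one in $z$, the function $\rho'\mapsto u_{0,\rho'}(y)$ is $1$-Lipschitz. Thus $\rho\ge1$. Computing $\lambda$ at both discs by \eqref{lambda}, we find that the coefficients of $S_i=\sum c_{ij}z^j$ satisfy
\[
u(c_{ij})+q\lambda\ge\max\{0,(q-j)\rho\}.
\]

The Sylvester matrix has rows $z^eS_i$ for $0\le e<2q$ and $i=0,1$, and columns $z^l$ for $0\le l<4q$. Its entries are $c_{i,l-e}$. In a term of the determinant, the columns $l<2q$ are matched with rows whose indices $e$ sum to at least $q(q-1)$. Hence
\[
v(R)+4q^2\lambda\ge\big(2q^2-q(2q-1)+q(q-1)\big)\rho=q^2\rho.
\]
This gives $\gamma\ge\frac14$.
\end{proof}

\subsection{Proof of Theorems~\ref{mainhyp}(2) and~\ref{main3}}
Take $n=d-1\ge2$ and $s=k$. Let $b(u)$ be a general polynomial with Newton polytope $\Pi_k$, and consider
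\[
X_0=\{y_1^2-u_1y_2^2=b(u)\}\subset(\bC^*)^{n+2}.
\]

\begin{lem}\label{exfano}
Put $\beta=\frac1{4(k+11)}$. Then $X_0$ is birational to a Fano variety $X$ carrying a $\beta$-lc pair $(X,B)$ with $K_X+B\sim_\bQ0$.
\end{lem}
\begin{proof}
For $(\eta_1,\eta_2,p)\in\bR^2\times\bR^n$, put $\xi=\eta_1-\eta_2-p_1/2$ and $\zeta=\eta_1+\eta_2+p_1/2$. Define convex piecewise linear functions
\[
\phi_0=\max\{|\xi|,\ \zeta+\phi_{\Pi_k}(p)\},\qquad\phi_1=\beta(|\xi|-\zeta)+\tfrac14\phi_\Pi(p),
\]
and let $\phi=\phi_0+\phi_1$. The function $\phi_0-\zeta$ is the one attached to the Newton polytope of $X_0$.

Since $\phi_0\ge\max\{0,\zeta\}$, we have $\phi\ge\beta(|\xi|+|\zeta|)+\frac14\phi_\Pi(p)$. By Lemma~\ref{sylvester}, $\phi\ge\beta$ on all nonzero lattice vectors.

On the other hand, $\phi\le1$ on $(1,0,0)$, $(0,1,0)$, and $(-1,-1,0)$. Each $v_j$ has a lattice lift with $|\xi|\le\frac12$ and $-2<\zeta+\phi_{\Pi_k}(v_j)\le0$. By \eqref{contain}, on this lift
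\[
\phi\le\tfrac12+\beta(k+11)+\tfrac14=1.
\]
Together these vectors positively span $\bR^{n+2}$. Let $T$ be the projective toric variety of the fan over the faces of their convex hull. Let $T'\to T$ be a projective toric resolution on whose cones $\phi_0$ and $\phi_1$ are linear.

Up to torus translation, the closure $X'\subset T'$ of $X_0$ is a general member of a base-point free system. Moreover $X'\sim_\bQ D(\phi_0)$. Take a general effective $G\sim_\bQ D(\phi_1)$ with small coefficients, and put $B'=G+D(1-\phi)$. Then
\[
K_{T'}+X'+B'\sim_\bQ0,
\]
and $(X',B'|_{X'})$ is log smooth with coefficients at most $1-\beta$.

The push-forward of $B'$ to $T$ is effective. Let $X_1$ be the normalization of the image of $X'$ in $T$, and let $B_1\ge0$ be the different \cite[Section 4.1]{Kol13}. Then $(X_1,B_1)$ is crepant to $(X',B'|_{X'})$, so it is a $\beta$-lc log Calabi--Yau pair.

The map defined by a multiple of $G$ recovers $u$ and $y_1/y_2$, so it is generically finite on $X_0$. Hence $G|_{X'}$ is big, and so is $B_1$. Pass to a small $\bQ$-factorialization, and let $X$ be the log canonical model of $(X_1,(1+t)B_1)$ for a small rational $t>0$; it exists by \cite{BCHM}. The induced pair $(X,B)$ is crepant to $(X_1,B_1)$, and $-K_X\sim_\bQ B$ is ample.
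\end{proof}

\begin{lem}\label{exdeg}
$\bdeg(X_0)\ge(k^{2^{d-2}}-8)/8$.
\end{lem}
\begin{proof}
By Bertini's theorem, the closure $\Delta\subset Z$ of $\{b=0\}$ is a smooth prime divisor in $|D(\phi_{\Pi_k})|$. Since $n\ge2$, the same theorem shows that $b(z^2,u_2,\dots,u_n)$ is irreducible. So $u_1$ is not a square on $\Delta$.

Suppose that $X_0$ is birational to a hypersurface of degree $N$. Let $W$ be a resolution of the hypersurface which maps to $Z$, and let $H$ be the pull-back of a hyperplane. Let $\Gamma$ be the intersection of $d-1$ general members of $|H|$. Write $g$ for its genus, and $e=\Sigma\cdot\Gamma\ge1$ for the degree of $u_n$ on it. Lemma~\ref{NF} and \eqref{pencil} give
\[
2g-2\ge(K_W+H)\cdot\Gamma\ge\tfrac14(ke_n-8)\,e.
\]
A general ratio of linear forms has degree $N$ on $\Gamma$, and it separates the points of a general fiber of $u_n|_\Gamma$. Thus $\Gamma$ is birational to a curve of bidegree $(N,e)$ in $\bP^1\times\bP^1$, and $g\le(N-1)(e-1)$. It follows that $N\ge(ke_n-8)/8$. Finally, $ke_n\ge k^{2^{n-1}}=k^{2^{d-2}}$.
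\end{proof}

Given a small $\epsilon$, choose the largest $k$ with $\frac1{4(k+11)}>\epsilon$. The Fano variety of Lemma~\ref{exfano} is of $\epsilon$-CY type. By Lemma~\ref{exdeg} it has $\bdeg(X)\ge c\epsilon^{-2^{d-2}}$. This proves Theorem~\ref{mainhyp}(2).

For $d=3$ both exponents in Theorem~\ref{mainhyp} equal $2$, which proves Theorem~\ref{main3}.\qed

\end{document}
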